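# Stationary Vlasov–Poisson–Boltzmann system with large data in planar geometry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study planar stationary solutions of the hard-sphere Vlasov–Poisson–Boltzmann system without any smallness assumption. In a slab, we construct bounded nonnegative solutions for axisymmetric inflow data of any size, and for diffuse reflection with arbitrary wall temperatures and total mass. The applied voltage, the doping profile and the Debye length are arbitrary. On the whole line, with Boltzmann electrons, we prove that ion-acoustic shock profiles exist at every supersonic Mach number. On a half-line, we construct collisional sheaths under the Bohm condition and an explicit entropy condition at the wall. All three results rest on a weighted $L^\infty$ estimate that allows trapped and reflected particles and is independent of the width of the slab.

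## 1. Introduction

The Vlasov–Poisson–Boltzmann (VPB) system models a rarefied gas of charged particles that collide with one another and move in the field they generate. Its stationary solutions describe diodes, wall sheaths and shock layers, which are usually far from equilibrium. We consider the planar problem

$$v_1\partial_xF-\phi'\,\partial_{v_1}F=Q(F,F),\qquad x\in I\subset\mathbb R,\quad v=(v_1,v_\perp)\in\mathbb R^3,\tag{1.1}$$

$$-\varepsilon^2\phi''=\rho-n_0(x)-n_1e^{\phi},\qquad \rho=\int_{\mathbb R^3}F\,dv.\tag{1.2}$$

Here $\varepsilon>0$ is the ratio of the Debye length to the mean free path, $n_0$ is a doping profile, and $n_1e^\phi$, with $n_1\ge0$, is the density of Boltzmann electrons. The hard-sphere operator is $Q(F,F)=Q^+(F,F)-\nu[F]F$, where

$$Q^+(F,F)=\iint|v-v_*|F(v')F(v_*')\,d\sigma\,dv_*,\qquad \nu[F]=\int|v-v_*|F(v_*)\,dv_*,$$

$v',v_*'=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$, and $d\sigma$ is the uniform probability on $\mathbb S^2$.

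Near a Maxwellian, boundary value problems are treated by the $L^2$–$L^\infty$ method [17, 14]. The time-dependent VPB system was solved near equilibrium in convex domains in [8], and has renormalized solutions for large data [23]. Recently Chen and Jin [10] constructed stationary VPB solutions in a convex domain and proved their stability. They assume that the inflow is close to a Maxwellian and that a small confining external field dominates the self-consistent one. They leave diffuse reflection open. Stationary solutions with large data are known for collisionless plasmas [16, 25] and, in measure or $L^1$ classes, for a neutral gas in a slab [2, 3].

Kinetic shock profiles of small amplitude were constructed in [7, 21, 22], and more recently for the Landau equation [1] and for mixtures [12]. Pogan and Zumbrun [24] single out large amplitude as a basic open problem. For the bipolar VPB system, [19] treats weak neutral Boltzmann shocks. Ion-acoustic shocks with a nontrivial field have been studied for fluid models [11, 13]. Collisionless shocks and sheaths are analysed in [26, 27], and small neutral boundary layers in [28]. We know of no earlier existence result for (1.1)–(1.2) far from equilibrium.

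This paper gives three such results:

1. stationary solutions in a slab for large data, with inflow or diffuse reflection;
2. ion-acoustic shock profiles of arbitrary strength;
3. collisional sheaths of large amplitude.

### 1.1. Basic setting

All functions of $v$ are **axisymmetric**, that is, they depend only on $v_1$ and $|v_\perp|$. We use the weight and the Maxwellians

$$w(v)=\exp\big(\log^2(e+|v|^2)\big),\qquad M_{[\rho,U,\theta]}=\frac{\rho}{(2\pi\theta)^{3/2}}e^{-|v-Ue_1|^2/2\theta}.$$

The weight $w$ grows faster than every polynomial. Inflow data $F_b$ are *admissible* if they are continuous and nonnegative on the closed incoming half-spaces and $wF_b$ is bounded.

Let $I$ be a closed interval. The backward characteristic from $(x,v)$ solves $\dot X=-V_1$, $\dot V_1=\phi'(X)$, $V_\perp=v_\perp$. Let $t_b\in[0,\infty]$ be its exit time, which is infinite for trapped particles. Given a source $S$ and a frequency $\nu$, set

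$$F(x,v)=\mathbf 1_{t_b<\infty}\,e^{-\int_0^{t_b}\nu}F_b(X(t_b),V(t_b))+\int_0^{t_b}e^{-\int_0^t\nu}S(X(t),V(t))\,dt,\tag{1.3}$$

where $\nu$ is evaluated along the characteristic.

**Definition 1.** Let $\phi\in C_b^2(I)$. A function $F\ge0$ is a *solution* of (1.1) if $wF$ is bounded, $S=Q^+(F,F)$ and $\nu=\nu[F]$ are continuous, $\inf\nu/\langle v\rangle>0$, and (1.3) holds everywhere.

### 1.2. Stationary problem in a slab

**Theorem 1.** *Let $I=[x_-,x_+]$, $\varepsilon>0$, $n_0\in C(I)$, $n_1\ge0$ and $\phi_\pm\in\mathbb R$ be arbitrary.*

*(a) For all admissible inflow data $F_b\not\equiv0$, the system (1.1)–(1.2) has a solution with $\phi(x_\pm)=\phi_\pm$.*

*(b) For all $\theta_\pm>0$ and $\mathfrak m>0$, it has a solution with $\phi(x_\pm)=\phi_\pm$, $\int_I\rho=\mathfrak m$, and*

$$F(x_\pm,v)=\frac{e^{-|v|^2/2\theta_\pm}}{2\pi\theta_\pm^2}\int_{\pm v_{*1}>0}|v_{*1}|F(x_\pm,v_*)\,dv_*\qquad\text{for }\pm v_1<0.$$

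**Remark 1.** Up to the unit of length, the planar version of the system in [10] is the case $n_1=0$, $n_0=e^{-\phi_E}+\phi_E''$, with $\phi$ the total potential. Theorem 1 puts no size or sign condition on $\phi_E$. In part (a), one wall may be completely absorbing.

### 1.3. Shock profiles and sheaths

Now take $n_0=0$ and $n_1=1$. Fix an upstream state $M_-=M_{[1,u,T]}$ that satisfies the supersonic, or Bohm, condition

$$u>\sqrt{1+5T/3}.\tag{1.4}$$

A *constant state* is a pair $F=M_{[\rho,U,\theta]}$, $\phi=\log\rho$. Its fluxes and its entropy are

$$\mathbf J=\Big(\rho U,\ \rho(U^2+\theta+1),\ \rho U\big(\tfrac12U^2+\tfrac52\theta+\log\rho\big)\Big),\qquad s=\tfrac32\log\theta-\log\rho.$$

We write $\mathbf J_-$ and $s_-$ for their upstream values.

**Theorem 2.** *Let $\varepsilon,T>0$ and assume (1.4). There is exactly one other constant state $M_+=M_{[\rho_+,u_+,T_+]}$ with fluxes $\mathbf J_-$. It is subsonic, $\rho_+>1$ and $s_+>s_-$. The system (1.1)–(1.2) has a continuous solution on $\mathbb R$ such that, for every $k$,*

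$$\lim_{x\to\pm\infty}\|\langle v\rangle^k(F(x,\cdot)-M_\pm)\|_\infty=0,\qquad\phi(-\infty)=0,\qquad\phi(+\infty)=\log\rho_+.$$

Put $H(a|b)=a\log(a/b)-a+b$ and

$$M_\phi=e^{-\phi/T}M_-,\qquad G(\phi)=e^{-\phi/T}-1+\frac{e^\phi-1}{T}.$$

The function $G$ is strictly convex, with minimum $G(0)=0$.

**Theorem 3.** *Let $\varepsilon,T>0$ and assume (1.4). Let $F_w$ be admissible, let $\phi_w\in\mathbb R$, and suppose that*

$$\mathcal B(F_w,\phi_w):=\int_{v_1<0}|v_1|H(F_w|M_{\phi_w})\,dv+uG(\phi_w)<u(s_+-s_-).\tag{1.5}$$

*Then (1.1)–(1.2) has a solution on $(-\infty,0]$ with inflow $F_w$ and $\phi(0)=\phi_w$. It converges to $(M_-,0)$ as $x\to-\infty$ in the sense of Theorem 2. For an absorbing wall, $F_w=0$, and any $\phi_w$ and $T$, condition (1.5) holds for all sufficiently large $u$.*

**Remark 2.** These are existence theorems in planar geometry. We do not prove uniqueness, dynamical stability, or a large-data result in three-dimensional domains. Condition (1.5) is only sufficient, and it does not cover an absorbing wall close to the sonic speed.

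### 1.4. Main difficulties and proof strategy

- **Density bound.** The field can stop a beam and focus it, and trapped particles never see the walls. We use the sign in the Poisson equation, which makes $\phi$ concave wherever $\rho$ is large. Increasing test functions then give a Harnack inequality in the direction of the force, and it bounds $\int|v_1|^{1+a}F\,dv$ for every small $a>0$. The Duhamel formula for $\rho$ loses a factor $a\log\sup\rho$. The entropy production gains exactly one logarithm, so the estimate closes for small $a$.

- **Cold waves.** Unlike a neutral gas, a plasma has monokinetic states with the same fluxes as a warm upstream state. We show that these cannot occur near a local minimum of $\phi$. Collisions there create a warm population, which then spreads over every potential barrier.

- **Pinning the shock.** We solve a problem on $[-L,L]$ and prescribe a relative entropy flux at $x=0$. Under (1.4), this flux has a strict local maximum at $M_-$ among constant states. That identifies the upstream state as $L\to\infty$.

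Several tools are borrowed. The representation of $Q^+$ is Carleman's [9], its compactness goes back to Lions [20], and we use Povzner's inequality in Bobylev's form [5]. Arkeryd and Nouri [3] used the entropy production to prevent concentration in stationary problems. Entropy flux inequalities for half-space problems appear in [6]. Constructing waves by degree theory on expanding intervals follows [4].

### 1.5. Outline of the paper

Section 2 collects preliminary facts. Sections 3 and 4 prove the a priori estimates. Section 5 proves Theorem 1, and Section 6 proves Theorems 2 and 3.

### 1.6. Notation

We write $\langle v\rangle=(1+|v|^2)^{1/2}$, $\mu=M_{[1,0,1]}$, $E=-\phi'$, and

$$m_k=\int|v|^kF\,dv,\qquad N_k=\int|v_1|^kF\,dv.$$

The letter $J$ denotes any subinterval of $I$ of length at most one. We also set

$$K(a,r,R)=\{v_1\ge a,\ |v_\perp|\ge r,\ |v|\le R\},\qquad K_r=K(r,r,1/r).$$

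## 2. Preliminary

### 2.1. Properties of the collision operator

We often use the following elementary fact.

**(U)** Under $d\sigma$, each of $v_1'$ and $v_{*1}'$ is uniformly distributed on an interval of length $|v-v_*|$.

**Lemma 1.** *Let $f\ge0$ be bounded and rapidly decreasing. Write $Q^+=Q^+(f,f)$ and $\nu=\nu[f]$.*

*(a) $\nu\ge\int\max(|v_\perp|,|v_{*\perp}|)f_*\,dv_*$, $\ \nu\ge\rho|v_1|-N_1$, and $|\nu-\rho|v||\le m_1$.*

*(b) If $wf_n$ is bounded, $f_n\rightharpoonup f$ weakly-$*$ and $v_n\to v$, then $Q^+(f_n,f_n)(v_n)\to Q^+(v)$.*

*(c) For every $\delta>0$, $\ \|Q^+\|_\infty\le\delta\|f\|_\infty\|\langle v\rangle^2f\|_1+C_\delta\|f\|_\infty^{2/3}\|f\|_1^{4/3}$.*

*(d) $wQ^+\le\dfrac{C\langle v\rangle}{\log(e+|v|^2)}\|wf\|_\infty\|\langle v\rangle^{10}f\|_\infty$.*

*(e) For $k\ge0$, $\ \int\langle v\rangle^kQ^+dv_\perp\le C_k\,\rho\int\langle v\rangle^kf\,dv$.*

*Proof.* For the first bound in (a), average over $v_{*\perp}\mapsto-v_{*\perp}$. The other two follow from the triangle inequality.

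Since $v'$ is uniform on the sphere with diameter $[v,v_*]$,

$$Q^+(v)=\frac1\pi\iint f(y)f(z)\,\delta_0\big((y-v)\cdot(z-v)\big)\,dy\,dz=2\langle f_v,\mathcal Rf_v\rangle_{L^2(\mathbb S^2)}.\tag{2.1}$$

Here $f_v(\omega)=\int_0^\infty f(v+r\omega)\,r\,dr$, the sphere carries surface measure, and $\mathcal R$ averages over the great circle $\omega^\perp$. On spherical harmonics of degree $l$, the operator $\mathcal R$ is multiplication by the Legendre value $P_l(0)$, which tends to $0$. Hence $\mathcal R$ is compact, and

$$\langle g,\mathcal Rg\rangle\le\delta\|g\|_2^2+C_\delta\|g\|_1^2.$$

Moreover,

$$\|f_v\|_2^2\le\pi\int\langle y\rangle^2f^2\,dy,\qquad\|f_v\|_1=\int\frac{f(y)}{|y-v|}\,dy\le C\|f\|_\infty^{1/3}\|f\|_1^{2/3},$$

the first by Cauchy–Schwarz in $r$. This gives (c). In (b), $(f_n)_{v_n}\rightharpoonup f_v$ in $L^2(\mathbb S^2)$, so (b) follows from the compactness of $\mathcal R$.

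For (d), write $w=W(|v|^2)$. By symmetry we may restrict (2.1) to $|y|\le|z|$. Since $|y|^2+|z|^2\ge|v|^2$ there, we have $|z|^2\ge m:=\max(|v|^2-|y|^2,|v|^2/2)$. The integral of $1/w$ over the part of any plane where $|z|^2\ge m$ is at most

$$\pi\int_m^\infty\frac{dt}{W(t)}\le\frac{\pi(e+m)}{W(m)\log(e+m)}.$$

The ratio $W(|v|^2)/W(m)$ is bounded if $|y|^2\le|v|$. Otherwise it is at most $(e+|v|^2)^{2\log2}\le C\langle y\rangle^6$. Now (d) follows from $\int\langle y\rangle^{-4}|y-v|^{-1}dy\le C/\langle v\rangle$.

Finally, (U) and $\langle v'\rangle^k\le C_k(\langle v\rangle^k+\langle v_*\rangle^k)$ give (e) for almost every $v_1$. It holds for every $v_1$ by continuity of $Q^+$ and Fatou's lemma. ∎

### 2.2. Estimates along the characteristics

A function given by (1.3) is absolutely continuous along characteristics, and the flow preserves Lebesgue measure. Green's formula therefore gives

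$$\frac d{dx}\int v_1\psi F\,dv=E\int F\,\partial_{v_1}\psi\,dv+\int(S-\nu F)\psi\,dv\tag{2.2}$$

for $\psi(v)\in W^{1,1}_{\rm loc}$ with $\psi$ and $\nabla\psi$ of polynomial growth at infinity. For a solution of (1.1), it follows that

$$j=\int v_1F\,dv\ \text{ and }\ q=\int v_1\big(\tfrac12|v|^2+\phi\big)F\,dv\ \text{ are constant},\qquad N_2'=-\rho\phi'.\tag{2.3}$$

If (1.2) also holds, then

$$p:=N_2+n_1e^\phi-\tfrac12\varepsilon^2\phi'^2\quad\text{satisfies}\quad p'=-n_0\phi'.\tag{2.4}$$

**Lemma 2.** *Let the intervals $I_n$ be fixed, or increase to $\mathbb R$, or increase to a half-line with a common endpoint. Let $F_n$ be given on $I_n$ by (1.3), with continuous data satisfying*

$$0\le wS_n\le C\langle v\rangle,\qquad c\langle v\rangle\le\nu_n\le C\langle v\rangle,\qquad\|\phi_n\|_{C^2}+\|wF_{b,n}\|_\infty\le C.$$

*(a) The functions $wF_n$ are uniformly bounded. The functions $Q^+(F_n,F_n)$, $\nu[F_n]$ and $\rho[F_n]$ are continuous, and converge locally uniformly along a subsequence.*

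*(b) Suppose the data converge locally uniformly, with $\phi_n$ converging in $C^2_{\rm loc}$. Let $F$ be given by (1.3) with the limit data. Then $F_n(x,v)\to F(x,v)$ for every $x$ and almost every $v$. If the limit interval is $\mathbb R$, the convergence is locally uniform and $F$ is continuous.*

*Proof.* Since $|V|^2-|v|^2$ is bounded, $w(V)$ and $w(v)$ are comparable. Thus (1.3) gives

$$\|wF\|_\infty\le C\|wF_b\|_\infty+C\|wS/\nu\|_\infty.\tag{2.5}$$

By (2.2), the functions $x\mapsto\int F_n\psi\,dv$ are uniformly Lipschitz for each $\psi\in C_c^\infty(\{v_1\ne0\})$. Such $\psi$ are dense in $L^1$. Hence $x\mapsto F_n(x,\cdot)$ is equicontinuous in the weak-$*$ topology, and (a) follows from Arzelà–Ascoli and Lemma 1(b).

For (b), the characteristics converge on bounded time intervals, and times larger than $t$ contribute $O(e^{-ct})$ to (1.3). Finite exit times converge unless the exit is grazing. At fixed $x$, grazing forces $v_1^2/2+\phi(x)$ to equal a wall value of $\phi$, which defines a null set of velocities. ∎

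In particular, uniformly bounded solutions of (1.1)–(1.2) with $\nu\ge c\langle v\rangle$ converge along a subsequence to a solution, provided the data at any remaining wall are fixed. The convergence of $\phi_n''$ comes from that of $\rho_n$.

### 2.3. Entropy production

Every solution satisfies

$$\frac d{dx}\int v_1F\log F\,dv=-D,\qquad D=\frac14\iiint|v-v_*|(F'F_*'-FF_*)\log\frac{F'F_*'}{FF_*}.\tag{2.6}$$

To see this, apply Green's formula to $\int_0^F\log(t+\delta)\,dt$ and let $\delta\downarrow0$. The function $\nu F\log F$ is integrable. Monotone convergence then shows that $Q^+\log F$ is integrable, which justifies the usual symmetrization.

Let $\Omega$ be a set of triples $(v,v_*,\sigma)$ on which $|v-v_*|\ge b$. The function $(y-z)\log(y/z)$ is convex and homogeneous of degree one, so

$$D\ge\frac b4(P-P')\log\frac P{P'},\qquad P=\int_\Omega FF_*,\quad P'=\int_\Omega F'F_*'.\tag{2.7}$$

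The same holds with $D$, $P$ and $P'$ all integrated in $x$.

**Lemma 3.** *If a solution of (1.1) has $D=0$ almost everywhere, then $F=e^{-\phi/\theta}M_{[\rho,U,\theta]}$ almost everywhere, for some constants $\rho,U,\theta$. If $U\ne0$, then $\phi$ is constant.*

*Proof.* For almost every $x$, $F(x,\cdot)$ is a Maxwellian and $Q=0$. So $F$ is constant along almost every characteristic. For two such points $x,x_0$ and large $v_1$, this gives

$$F(x,v)=F\big(x_0,\sqrt{v_1^2+2\phi(x)-2\phi(x_0)},\,v_\perp\big).$$

Take logarithms. The left side is a polynomial in $v$, so $U(\phi(x)-\phi(x_0))=0$, where $U$ is the mean velocity at $x_0$. The formula follows. ∎

## 3. A priori moment estimates and lower bounds

In Sections 3 and 4, $F$ solves (1.1) on $I=[x_-,x_+]$, where $|I|\ge1/A$ and $A\ge1$. We use the following hypotheses.

- **(A1)** $\|wF_b\|_\infty+\|\phi\|_\infty+\|\phi'\|_\infty\le A$.
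- **(A2)** $N_2\le A$ on $I$, and $\int_J\rho\le A$ for every $J$.
- **(A3)** $\phi''\le A$ on $I$, and $\phi''\le0$ wherever $\rho\ge A$.
- **(A4)** For every $x\in I$, the mass of $F(x,\cdot)$ in $\{|v_1|\ge1/A,\ |v_\perp|\ge1/A\}$ is at least $1/A$.

Constants depend on $A$ but not on the length of $I$.

**Lemma 4.** *Let $\alpha=\|wF_b\|_\infty>0$, and assume only that $|\phi(x_\pm)|\le A$. Then*

$$\int|v_1|\langle v\rangle^2F(x_\pm,v)\,dv+\int_ID\,dx\le C\alpha.$$

*Proof.* By (2.3), the total outgoing fluxes of mass and energy equal the incoming ones. This bounds the first term. By (2.6), $\int_ID$ is the incoming minus the outgoing flux of $F\log(F/\alpha)$. The incoming flux is nonpositive. For the outgoing one, use $-F\log(F/\alpha)\le|v|^2F+\alpha e^{-|v|^2}$. ∎

### 3.1. A Harnack inequality in the direction of the force

For $0<a\le2$, set

$$\psi_a=2(v_1)_+^a-(v_1)_-^a,\qquad Y_a=\int v_1\psi_aF\,dv.$$

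Then $\psi_a$ is increasing, and $N_{1+a}\le Y_a\le2N_{1+a}$.

**Lemma 5.** *Every solution satisfies*

$$Y_a'\ge E\int F\psi_a'\,dv+c_a\rho\,m_{1+a}-C_a\rho\,Y_a.\tag{3.1}$$

*Under (A1)–(A2), $\int_Jm_1\le C$. Under (A1)–(A3), $N_{1+a}\le C_a$ on $I$ for every $0<a<1$.*

*Proof.* Consider

$$|v-v_*|\int\big(\psi_a(v_1')+\psi_a(v_{*1}')-\psi_a(v_1)-\psi_a(v_{*1})\big)\,d\sigma.$$

This is a continuous function of $(v_1,v_{*1},r)$, where $r=|v_\perp-v_{*\perp}|$, and it is homogeneous of degree $1+a$. It is positive at $(0,0,1)$ by (U). Hence it is at least $c\,r^{1+a}-C(|v_1|^{1+a}+|v_{*1}|^{1+a})$. By axisymmetry and Jensen's inequality, $\iint FF_*r^{1+a}\ge\rho\int|v_\perp|^{1+a}F$. Now (2.2) gives (3.1).

Integrating (3.1) with $a=1$ yields $\int_Jm_1^2\le\int_J\rho\,m_2\le C$.

Let $a<1$ and $x_0\in I$. After a reflection, we may assume $E(x_0)\ge0$. Let $x_1\ge x_0$ be the first point at which $\rho\le2A$, or $x_1=x_+$ if there is none. By (A2), $x_1-x_0\le1$. By (A3), $E\ge0$ on $[x_0,x_1]$. So (3.1) gives $Y_a(x_0)\le e^{C_aA}Y_a(x_1)$. Finally $Y_a(x_1)\le C$, either by $N_{1+a}\le\rho+N_2$ or by Lemma 4. ∎

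### 3.2. Spreading of a warm population

Assume (A1)–(A2). Let $0<d<a\le R$ and $r\ge0$, and let $x\le y$ satisfy $2A(y-x)\le d^2$. Then

$$\int_{K(a-d,r,2R)}F(y,v)\,dv\ge c\Big(\int_{K(a,r,R)}F(x,v)\,dv+\int_x^y\!\!\int_{K(a,r,R)}Q^+\Big),\tag{3.2}$$

with $c=c(A,a,d,R)>0$. Indeed, a forward characteristic starting in $[x,y]\times K(a,r,R)$ reaches $y$ with $v_1$ changed by at most $d$. Along it,

$$\int\nu\,dt\le\frac1{a-d}\int_x^y(2R\rho+m_1)\le C.$$

Since the flow preserves $v_1\,dv$, (3.2) follows from (1.3). The mirror statement holds for $v_1<0$.

**Lemma 6.** *Assume (A1)–(A2), and suppose $\int_{K_r}F(x_0,v)\,dv\ge r$ for some $r>0$. Then for each $\ell>0$, (A4) holds on $[x_0,x_0+\ell]\cap I$ with a constant depending only on $A,r,\ell$.*

*Proof.* Let $\delta>0$ be small. Suppose $F(x,\cdot)$ has mass at least $m$ in $K(a,r',R)$, where $r/2\le r'\le r$. Consider pairs $v,v_*$ in this set for which the angle between $v_\perp$ and $-v_{*\perp}$ is at most $\delta$. By axisymmetry they have mass at least $\delta m^2/\pi$, and they satisfy $|v-v_*|\ge2r'\cos(\delta/2)$.

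The conditions $\delta\le\sigma_1\le2\delta$ and $\sigma_\perp\cdot(v_\perp+v_{*\perp})\ge0$ have probability at least $\delta/4$. They imply

$$v'\in K\big(a+\tfrac25\delta r,\ (1-5\delta^2)r',\ 2R\big).$$

So the integral of $Q^+$ over this set is bounded below.

Put $d=\delta r/10$ and $h=d^2/2A$. Suppose the mass in $K(a,r',R)$ is bounded below at a point $x$, with $a\ge r$. Apply (3.2) on $[x,x+h]$, then the collision estimate, then (3.2) again. We obtain a lower bound at $x+h$ for the mass in

$$K\big(a+\tfrac15\delta r,\ (1-5\delta^2)r',\ 8R\big).$$

Starting at $x_0$, repeat this $n=\lfloor1/(10\delta^2)\rfloor$ times, or until the wall is reached. Throughout, $r'\ge r/2$, and (3.2) gives (A4) on the intervals crossed. At the end $a\ge n\delta r/5$, which exceeds $1+\sqrt{2A\ell}$ if $\delta$ is small. One more application of (3.2), with $d=\sqrt{2A\ell}$, completes the proof. ∎

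### 3.3. High moments

**Lemma 7.** *Assume (A1)–(A2) and $\rho\ge1/A$. For every $k\ge3$,*

$$\int_J\rho\,m_{k+1}\,dx\le C_k,\qquad\sup_{x\in I}\int v_1^2|v|^kF\,dv\le C_k.$$

*Proof.* The quantities $|v'|^2$ and $|v_*'|^2$ equal $\frac12(|v|^2+|v_*|^2)(1\pm\beta t)$, where $0\le\beta\le1$ and $t$ is uniform on $[-1,1]$. By convexity,

$$\int(|v'|^k+|v_*'|^k)\,d\sigma\le\frac4{k+2}(|v|^2+|v_*|^2)^{k/2}.$$

Together with Lemma 1(a), this gives Povzner's inequality

$$\int Q|v|^k\,dv\le-\tfrac1{10}\rho\,m_{k+1}+Cm_km_1.$$

Only moments in $v_1$ are controlled so far, so we add a penalty on the cone $\Gamma=\{|v_1|\le\kappa|v|\}$, where $\kappa\le1/2$. Take

$$\psi=|v|^k\Big(1+B\chi\Big(\frac{v_1}{\kappa|v|}\Big)\Big),$$

with $\chi$ smooth and $\mathbf 1_{[-1,1]}\le\chi\le\mathbf 1_{[-2,2]}$. By (U), the added gain term is at most $CB\kappa\rho\,m_{k+1}$. By Lemma 1(a), the added loss term is at least $\frac B2\rho\int_\Gamma|v|^{k+1}F$. By Young's inequality,

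$$Cm_km_1\le\tfrac1{40}\rho\,m_{k+1}+C'\rho\int_\Gamma|v|^{k+1}F+\frac C\kappa m_kN_1.$$

Choose $B=2C'$, and then $\kappa$ small. The flux $Y=\int v_1\psi F$ satisfies

$$Y'\le-\tfrac1{20}\rho\,m_{k+1}+Cm_kN_1+Cm_{k-1}.$$

Write $m_{k+1}=\rho y^{k+1}$. Then $m_kN_1\le C\rho^{3/2}y^k$ and $m_{k-1}\le\rho y^{k-1}$. Both are at most $\delta\rho^2y^{k+1}+C_\delta\rho^{(3-k)/2}$. Since $\rho\ge1/A$ and $|Y|\le Cm_{k+1}$,

$$Y'\le-c\rho\,m_{k+1}+C\le-c'|Y|+C.$$

The inflow condition gives $Y(x_-)\le C$ and $Y(x_+)\ge-C$. As $Y$ decreases wherever $|Y|$ is large, $|Y|\le C$ on $I$. Integration proves the first estimate.

For the second, put $Z=\int v_1^2|v|^kF\le m_{k+2}$. By (2.2), $|Z'|\le C(\rho\,m_{k+2}+m_k)$. The first estimate bounds $Z$ in $W^{1,1}(J)$, and hence in $L^\infty$. ∎

## 4. A priori weighted $L^\infty$ estimate

**Proposition 4.** *Under (A1)–(A4), we have $wF\le C$ and $\nu\ge c\langle v\rangle$, with constants depending only on $A$.*

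*Proof.* By (A4), $\rho\ge1/A$, so $N_1\le(\rho N_2)^{1/2}\le A\rho$. Lemma 1(a) gives

$$\nu\ge\max\{A^{-2},\ \rho|v_\perp|,\ \rho(|v_1|-A)\}\ge c\langle v\rangle.$$

**Step 1. An $L\log L$ bound for $\rho$.** Put $b=1/A$ and

$$\Omega=\{|v_1|\le b/2,\ |v_{*1}|\ge b,\ |v_1'|\ge b/16,\ |v_{*1}'|\ge b/16\}.$$

Where $\rho$ is large, (A2) shows that at least half of the mass has $|v_1|\le b/2$. By (U), each of the last two conditions fails with probability at most $1/4$. So in (2.7), $P\ge b\rho/4$ and $P'\le(256N_2/b^2)^2\le C$. Hence $D\ge c\rho\log\rho$ where $\rho$ is large. Lemma 4 gives

$$\int_J\rho\log_+\rho\,dx\le C.\tag{4.1}$$

**Step 2. An estimate along characteristics.** For $0<\delta_1<\delta_2\le1$, every $x$, and every function $\chi\ge0$ on $I$, we claim that

$$\int_{\delta_1<|v_1|<\delta_2}\int_0^{t_b}e^{-ct}\chi(X(t))\,dt\,dv_1\le C\Big(1+\log\frac{\delta_2}{\delta_1}\Big)\sup_J\int_J\chi.\tag{4.2}$$

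The velocity solves $\ddot V_1+\phi''(X)V_1=0$, and $\phi''\le A$. By Sturm comparison, its zeros are at least $\pi/\sqrt A$ apart. So $X$ has a bounded number of monotone pieces on each time interval $[n,n+1]$. There, $|X-x|\le C(n+1)$ by (A1).

On each piece, change variables to $y=X(t)$. Then $dt=(v_1^2+\beta)^{-1/2}dy$, with $\beta=2\phi(x)-2\phi(y)$. Uniformly in $\beta\in\mathbb R$,

$$\int_{\delta_1<|v_1|<\delta_2,\ v_1^2+\beta>0}\frac{dv_1}{\sqrt{v_1^2+\beta}}\le C\Big(1+\log\frac{\delta_2}{\delta_1}\Big).$$

Indeed, if $\beta<0$ the range $v_1^2<4|\beta|$ contributes a constant, and everywhere else the integrand is at most $2/|v_1|$. Summing over $n$ proves (4.2).

**Step 3. The density bound.** Let $\bar\rho=\max_I\rho$, which we may assume to be large. The path $(X,V_1)$ does not depend on $v_\perp$. So (1.3) and Lemma 1(e) give

$$\int F(x,v)\,dv_\perp\le C+C\int_0^{t_b}e^{-ct}\rho(X(t))^2\,dt.\tag{4.3}$$

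Let $0<a<1$, and set $\delta_1=\bar\rho^{\,-1-a}$ and $\delta_2=\bar\rho^{\,-1+a}$. We split $\rho(x)$ into three parts.

- By (4.3), the range $|v_1|\le\delta_1$ contributes at most $C\bar\rho^{\,1-a}$.
- By Lemma 5, the range $|v_1|\ge\delta_2$ contributes at most $C_a\bar\rho^{\,1-a^2}$.
- In between, write $\rho^2\le\bar\rho^{\,1/2}+\chi$ with $\chi=\rho^2\mathbf 1_{\rho>\bar\rho^{1/4}}$. By (4.1), $\int_J\chi\le C\bar\rho/\log\bar\rho$, and we apply (4.2).

Altogether,

$$\bar\rho\le C\bar\rho^{\,1-a}+C_a\bar\rho^{\,1-a^2}+C\bar\rho^{\,1/2}+\frac{C\bar\rho}{\log\bar\rho}+Ca\bar\rho,$$

where $C$ does not depend on $a$. Choosing $a$ with $Ca\le1/2$ bounds $\bar\rho$.

**Step 4. Pointwise bounds.** Let $k\ge3$, $f=\langle v\rangle^kF$ and $\bar m=\sup_x\int f\,dv$. By (1.3), Lemma 1(e) and Step 3, $\int f\,dv_\perp\le C(1+\bar m)$. By Lemma 7, $\int_{|v_1|>\delta}f\,dv\le C\delta^{-2}$. Thus $\bar m\le C\delta(1+\bar m)+C\delta^{-2}$, which bounds $\bar m$ for every $k$.

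Now take $k=10$. Since $\langle v\rangle\le\langle v'\rangle\langle v_*'\rangle$, (1.3) and Lemma 1(c) give

$$\|f\|_\infty\le C+C\|Q^+(f,f)\|_\infty\le C+C\delta\|f\|_\infty+C_\delta\|f\|_\infty^{2/3}.$$

So $f$ and $Q^+(F,F)$ are bounded. Finally, use Lemma 1(d) for $|v|>R$ in (2.5):

$$\|wF\|_\infty\le C_R+\frac C{\log R}\|wF\|_\infty.$$

Taking $R$ large completes the proof. ∎

## 5. Construction of steady solutions

### 5.1. The fixed point map

Let $I$ be compact. Let $\mathcal Z$ be the Banach space of continuous triples $z=(S,\nu,\rho)$ with finite norm

$$\|wS/\langle v\rangle\|_\infty+\|\nu/\langle v\rangle\|_\infty+\|\rho\|_\infty.$$

Let $\mathcal Z_+$ be its nonnegative cone. Let $O\subset\mathcal Z_+$ be the relatively open set on which $\nu/\langle v\rangle$ and $\rho$ have positive infimum.

Given $z\in O$, solve (1.2) with density $\rho$, define $F$ by (1.3), and put

$$\mathcal K(z)=\big(Q^+(F,F),\ \nu[F],\ \rho[F]\big).$$

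The boundary conditions for $\phi$ are Dirichlet conditions or those of (6.3) below. In both cases, sub- and supersolutions and the maximum principle give a unique $\phi\in C^2(I)$, depending continuously on the data.

By Lemma 2, $\mathcal K$ is continuous in $z$ and the data. It is compact on each set $\{\|z\|\le C,\ \nu\ge c\langle v\rangle,\ \rho\ge c\}$. Here Lemma 1(a),(d) upgrade locally uniform convergence to convergence in $\mathcal Z$. The fixed points of $\mathcal K$ in $O$ are solutions.

We use three standard properties of the fixed point index for locally compact maps on relatively open subsets of a closed convex set [15].

- The fixed point of a constant map has index $1$.
- The empty set has index $0$.
- Let $\Sigma$ be the set of fixed points $(\tau,z)$ of a homotopy $\mathcal K_\tau$. If $\Sigma_0\subset\Sigma$ is compact and open in $\Sigma$, then the index of its slice at $\tau$ is independent of $\tau$.

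**Lemma 8.** *Suppose that the force is set to zero and the inflow at both walls is the same Maxwellian $M$. Then $\mathcal K$ has exactly one fixed point $z_M$, and its index is $1$.*

*Proof.* Let $z_M=(\nu[M]M,\nu[M],\rho[M])$. At a fixed point of $\tau\mathcal K+(1-\tau)z_M$, the function $F$ solves

$$v_1\partial_xF=\tau Q(F,F)+(1-\tau)\nu[M](M-F).$$

As in (2.6),

$$0\le\Big[\int v_1H(F|M)\,dv\Big]_{x_-}^{x_+}=-\tau\int_ID-(1-\tau)\iint\nu[M](F-M)\log\frac FM.$$

So $F=M$, where we use Lemma 3 if $\tau=1$. At $\tau=0$ the map is constant. ∎

To treat diffuse reflection, take the inflow $e^{y_\pm}M_{[1,0,\theta_\pm]}$ and regard $y_\pm\in\mathbb R$ as two more unknowns. Extend $\mathcal K$ by

$$y_\pm\mapsto\beta\,(y_\pm-g\pm j),\qquad g=\log\Big(\frac1{\mathfrak m}\int_I\rho[F]\Big),\qquad j=\int v_1F(x_-,v)\,dv.\tag{5.1}$$

For $\beta=1$, fixed points have $g=j=0$. These are exactly the conditions of Theorem 1(b). For $\beta=0$, we recover an inflow problem.

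The *reference data* are $n_0=0$, $n_1=1$ and $\phi_\pm=0$. We add $F_b=\mu$ in case (a), and $\theta_\pm=1$, $\mathfrak m=|I|$ in case (b).

**Lemma 9.** *For the reference data, both problems have exactly one fixed point, and its index is $1$.*

*Proof.* Replace the force by $-\lambda\phi'$, and let $(\lambda,\beta)\in[0,1]^2$. At a fixed point, (2.3), (2.6) and $H\ge0$ give

$$\int_ID\le(y_--y_+)j.$$

By (5.1), $(1-\beta)(y_--y_+)=-2\beta j$, so the right side is nonpositive. Lemma 3 now gives $y_-=y_+=y$ and $F=e^{y-\lambda\phi}\mu$.

By the maximum principle, $\phi$ lies between $0$ and $y/(1+\lambda)$. So $g$ has the sign of $y$. Since $(1-\beta)y=-\beta g$, we get $y=0$, $\phi=0$ and $F=\mu$. We may therefore deform to $\lambda=\beta=0$ and continue with the homotopy of Lemma 8. ∎

Now join the given data to the reference data by a line segment. To prove Theorem 1, it suffices to verify (A1)–(A4) uniformly along this segment, and to bound $y_\pm$ in case (b). Proposition 4 then shows that the whole fixed point set is compact, so its final slice has index $1$. In the rest of this section, constants may depend on all the data.

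### 5.2. Proof of Theorem 1(a)

Let $B=1+\|\phi'\|_\infty$. By (2.4), the oscillation of $p$ is at most $CB$. Lemma 4 gives $N_2\le C$ at the walls, so $p\le C$ there. Also $p\ge-C$ at a point where $\phi'$ equals its mean. Hence $|p|\le CB$.

Each of $\phi$ and $N_2$ attains its maximum at a wall or at a zero of $\phi'$, by (2.3). So $n_1e^\phi+N_2\le CB$ on $I$. The definition of $p$ then gives $B^2\le CB$.

Thus $\phi$, $\phi'$ and $N_2$ are bounded. Integrating (1.2) bounds $\int_I\rho$, and (A3) is immediate from (1.2).

After a reflection, $F_b\not\equiv0$ at $x_-$. Along the whole segment, the inflow there has mass at least $r$ in $K_r$, for some $r>0$. Lemma 6 gives (A4). ∎

### 5.3. Proof of Theorem 1(b)

The mass is prescribed. Comparison with the equation in which $n_1=0$ bounds $\phi$ from above. So $\phi''$ is bounded in $L^1$, and $\phi,\phi'$ are bounded. Again (A3) holds. Put $\alpha=e^{y_-}+e^{y_+}$.

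**Upper bound for $\alpha$.** Lemma 4 gives $N_3(x_+)\le C\alpha$. By (3.1) and $N_1\le\rho+N_3$,

$$Y_2'\ge-C(1+\rho)(1+Y_2).$$

So $N_3\le C(1+\alpha)$ on $I$. The oscillation of $N_2$ is bounded by (2.3), and $N_2\ge c\alpha$ at one wall. At a point where $\rho=\mathfrak m/|I|$,

$$c\alpha-C\le N_2\le\rho^{1/3}N_3^{2/3}\le C(1+\alpha)^{2/3}.$$

Hence $\alpha\le C$, and (A1)–(A2) hold.

**Lower bound for $\alpha$.** Assume $y_-\ge y_+$, the other case being symmetric. By Lemma 5, we can fix $b\ge2\sqrt{2A|I|}$ so that at least half of the total mass has $|v|\le b$. Apply (3.2) from the left wall, and also towards each wall together with Lemma 4. For every $x$, this gives

$$\int_{K(20b,0,100b)}F\,dv\ge c\alpha,\qquad\int_{|v_1|\ge b,\ |v|\le101b}F\,dv\le C\alpha.\tag{5.2}$$

Use (2.7), integrated over $I$, with

$$\Omega=\{|v|\le b,\ v_*\in K(20b,0,100b),\ |v_1'|\ge b,\ |v_{*1}'|\ge b\}.$$

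By (U) and (5.2), $P\ge c\alpha$ and $P'\le C\alpha^2$. For small $\alpha$, Lemma 4 then gives $C\alpha\ge c\alpha\log(c/\alpha)$. So $\alpha\ge c$.

This bounds $y_-$ from below, and Lemma 6 gives (A4). Since $j=0$, the first inequality of (5.2) at $x_+$ also bounds $y_+$ from below. ∎

## 6. Shock profiles and sheaths

In this section $n_0=0$, $n_1=1$, and (1.4) holds. The vector $\mathbf J=(j,p,q)$ is constant in $x$. We write $\mathbf J_-=(u,p_-,ub_-)$, where

$$p_-=u^2+T+1,\qquad b_-=\tfrac12u^2+\tfrac52T.$$

### 6.1. Relative entropy flux and constant states

Define

$$\Psi(x)=-\int v_1H(F|M_\phi)\,dv+uG(\phi)-\frac{u\varepsilon^2}{2T}\phi'^2.\tag{6.1}$$

Expanding $\log M_\phi$ gives, with constants $c_0,c_1$ depending only on $u$ and $T$,

$$\Psi=-\int v_1F\log F\,dv+c_0+c_1j+\frac uTp-\frac qT,\qquad\text{so that}\qquad\Psi'=D\ge0.\tag{6.2}$$

For a constant state with fluxes $\mathbf J_-$, we have $\Psi=u(s-s_-)$.

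**Lemma 10.** *(a) At most one constant state other than $M_-$ has fluxes $\mathbf J_-$. Such a state is subsonic, and has $\rho>1$ and $s\ne s_-$.*

*(b) $\Psi<0$ at all constant states near $M_-$ other than $M_-$ itself.*

*(c) There are no $\rho,U>0$ and $\phi\in\mathbb R$ such that*

$$\rho U=u,\qquad uU+e^\phi=p_-,\qquad\tfrac12U^2+\phi=b_-,\qquad\rho\le e^\phi.$$

*Proof.* (a) The first two fluxes give $\rho=u/U$ and $\theta=p_-U/u-U^2-1$. The third reads $b(U):=\frac12U^2+\frac52\theta+\log\rho=b_-$. We compute

$$Ub'(U)=-4U^2+\frac{5p_-}{2u}U-1=\tfrac32\big(1+\tfrac53\theta-U^2\big).$$

The roots of this quadratic have product $1/4$. So the set $\{U>1,\ b'\le0\}$ is a half-line, on which $b$ is strictly decreasing. It contains all sonic and supersonic states with $\theta>0$. The subsonic states lie in the interval $\{b'>0\}$, to its left. Each of these two sets contains at most one solution.

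Let $\Pi=\rho(\theta+1)$ and $i=\frac52\theta+\log\rho$. Equality of the fluxes implies the Hugoniot relation $[i]=\frac12(1+1/\rho)[\Pi]$, where brackets denote jumps from $M_-$. Along an isentrope, $di=d\Pi/\rho$, and $1/\rho$ is a strictly convex function of $\Pi$. So two distinct states on one isentrope cannot satisfy this relation.

(b) Put $t=\theta/T-1$, $d=U-u$ and $k=1+1/T$. A direct computation gives

$$-\Psi=U\Big[\frac{\rho d^2}{2T}+\tfrac32\rho\big(t-\log(1+t)\big)+kH(\rho|1)\Big]+d\big(\rho t+k(\rho-1)\big).$$

Its quadratic part at $M_-$ is

$$\frac{3u}4\Big(t+\frac{2d}{3u}\Big)^2+\frac{ku}2\Big(\rho-1+\frac du\Big)^2+\frac{u^2-1-\frac53T}{2uT}\,d^2,$$

which is positive definite by (1.4).

(c) Let $\mathcal V(U)=uU+e^{b_--U^2/2}$. The conditions say that $\mathcal V(U)=p_-$ and $\mathcal V'(U)\le0$. For $0\le t\le T$, define $U_t\ge u$ and $p_t$ by

$$\tfrac12U_t^2+\tfrac52t+\log\frac u{U_t}=b_-,\qquad p_t=uU_t+\frac{(1+t)u}{U_t}.$$

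The set $\{\mathcal V'\le0\}$ is an interval with right endpoint $U_0$. So $\mathcal V(U)\ge\mathcal V(U_0)=p_0$. On the other hand, $p_T=p_-$ and

$$\frac{dp_t}{dt}=-\frac{3u}{2U_t}\cdot\frac{U_t^2-1-\frac53t}{U_t^2-1}<0.$$

Thus $p_0>p_-$, a contradiction. ∎

### 6.2. Estimates uniform in the width

On $[-L,L]$, with $L\ge1$, impose

$$\begin{aligned}
&\phi'(-L)=0,&&F(-L,v)=M_{\phi(-L)}(v)&&\text{for }v_1>0,\\
&(1-\kappa)(\phi(L)-\phi_w)+\kappa\phi'(L)=0,&&F(L,v)=F_w(v)&&\text{for }v_1<0.
\end{aligned}\tag{6.3}$$

Here $\kappa\in[0,1]$ and $|\phi_w|+\|wF_w\|_\infty\le B$. By (6.1),

$$\Psi(-L)=\int_{v_1<0}|v_1|H(F|M_\phi)\,dv+uG(\phi)\ge0,\qquad\Psi(L)\le\mathcal B(F_w,\phi(L)).\tag{6.4}$$

Suppose $\Psi(0)\le\eta\le1$. Then $\Psi(-L)\le\eta$, so $|\phi(-L)|\le C\sqrt\eta$. Use Young's inequality

$$y|F-M_\phi|\le H(F|M_\phi)+M_\phi(e^y-1-y)$$

at $x=-L$, with $y=\sqrt\eta\,\langle v\rangle^2/4T$. It gives $\int|v_1|\langle v\rangle^2|F-M_\phi|\,dv\le C\sqrt\eta$ there. Hence

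$$|\mathbf J-\mathbf J_-|\le C\sqrt\eta,\qquad C=C(u,T).\tag{6.5}$$

**Proposition 5.** *For each $B$ there are $\eta_0>0$ and $A$, independent of $L$, such that every solution with boundary conditions (6.3) and $\Psi(0)\le\eta_0$ satisfies (A1)–(A4).*

*Proof.* By (6.5), we may assume that $j\ge u/2$ and $|p-p_-|\le1$.

**Step 1. The field.** At a maximum of $\phi$, either $\phi\le\phi_w$ by (6.3), or $\phi'=0$ and so $e^\phi\le p$. At a minimum, either $\phi\ge\phi_w$, or $\phi'=0$ and $\phi''\ge0$. In the latter case $\rho\le e^\phi$ and $N_2\le p$, so $j^2\le\rho N_2\le pe^\phi$. Thus $|\phi|\le C$, and (A3) follows from (1.2).

Lemma 4 bounds $N_2$ at the walls, so (2.4) bounds $\phi'$ there. Since $|\phi|\le C$ and $\phi''\le C$, we get $|\phi'|\le C$ everywhere. Then (2.4) bounds $N_2$, (1.2) bounds $\int_J\rho$, and $\rho\ge j^2/N_2\ge c$. So (A1)–(A3) and Lemma 7 hold, with constants that do not deteriorate as $\eta_0$ decreases.

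**Step 2. Collisions near a minimum of $\phi$.** We claim that there is $\delta>0$ such that

$$|\mathbf J-\mathbf J_-|\le\delta,\quad|\phi'(x)|\le\delta,\quad\phi''(x)\ge-\delta\quad\Longrightarrow\quad\int_{K_\delta}Q^+(x,v)\,dv\ge\delta.\tag{6.6}$$

Suppose not, and take counterexamples with $\delta\to0$. They satisfy $\rho(x)\le e^{\phi(x)}+\varepsilon^2\delta$. Along a subsequence, $\phi(x)\to\bar\phi$, and $F(x,\cdot)$ converges vaguely to an axisymmetric measure $\bar F$ of mass at most $e^{\bar\phi}$. By Lemma 7,

$$\int_{|v|>R}|v_1||v|^2F\,dv\le\frac1R\,\rho^{1/2}\Big(\int v_1^2|v|^6F\,dv\Big)^{1/2}\le\frac CR.$$

So the three fluxes pass to the limit. In particular, the support of $\bar F$ contains a point $v$ with $v_1>0$.

Suppose the support contains a second point $v_*$. The sphere with diameter $[v,v_*]$ meets $\{v_1>0,\ v_\perp\ne0\}$ in a set of positive area. Then $\liminf\int_{K_r}Q^+>0$ for some fixed $r>0$, which contradicts the choice of the sequence. Hence $\bar F$ is a single atom on the positive axis. This contradicts Lemma 10(c), and (6.6) follows. Using (6.5), choose $\eta_0$ so that the first condition in (6.6) holds.

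**Step 3. Proof of (A4).** On an interval $[x_0-\ell,x_0+\ell]\subset[-L,L]$ with $\ell\ge1$, put

$$\tilde\phi=\phi+(1+\operatorname{osc}\phi)\frac{(x-x_0)^2}{\ell^2},\qquad\mathcal G=\{|\tilde\phi'|\le1/\ell,\ \tilde\phi''\ge0\}.$$

For $|\xi|<1/\ell$, the function $\tilde\phi-\xi(x-x_0)$ has an interior minimum. So $\tilde\phi'(\mathcal G)$ has measure $2/\ell$. Since $0\le\tilde\phi''\le C$ on $\mathcal G$, we get $|\mathcal G|\ge c/\ell$.

On $\mathcal G$ we have $|\phi'|\le C/\ell$ and $\phi''\ge-C/\ell^2$. Fix $\ell$ so large that (6.6) applies there. Some subinterval of length at most $\delta^2/8A$ contains a fixed fraction of $\mathcal G$. By (3.2), $\int_{K_r}F\ge r$ at its right endpoint, for a fixed $r>0$. The same holds at $-L$ by (6.3).

Every point of $[-L,L]$ lies at most $2\ell$ to the right of such a point. Lemma 6 gives (A4). ∎

By Proposition 4, the fixed points with $\Psi(0)\le\eta_0$ form a compact set along any continuous path of data. Here we use that $\Psi(0)$ is continuous on the fixed point set, by Lemma 2(b).

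**Lemma 11.** *For $\kappa=0$, $\phi_w=0$ and $F_w=M_-$, the only solution is $(M_-,0)$, and its index is $1$.*

*Proof.* Replace the force by $-\lambda\phi'$, where $0\le\lambda\le1$. Accordingly, use

$$M_\phi=e^{-\lambda\phi/T}M_-,\qquad G=e^{-\lambda\phi/T}-1+\frac\lambda T(e^\phi-1),\qquad p=N_2+\lambda\big(e^\phi-\tfrac12\varepsilon^2\phi'^2\big),$$

and multiply the last term of (6.1) by $\lambda$. Then $\Psi'=D$ and $\Psi(-L)\ge0\ge\Psi(L)$ still hold, so $D=0$. Lemma 3 and the inflow at $L$ give $F=M_-$, and then $\phi=0$. At $\lambda=0$, apply Lemma 8. ∎

### 6.3. The limit of infinite width

Consider a solution on a half-line or on $\mathbb R$, with $j>0$. The function $\Psi$ is bounded and monotone. By Lemma 2, any sequence of translates going to infinity has a subsequence that converges to a solution on $\mathbb R$ with constant $\Psi$. By Lemma 3, this limit is a constant state. We call it an *end state*. It has the same fluxes as the original solution, and its value of $\Psi$ is the limit of $\Psi(x)$. If the end state is unique, the solution converges to it in the sense of Theorem 2, because $wF$ is bounded.

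**Lemma 12.** *For each $B$ there is $\eta\in(0,\eta_0]$ with the following property. Take solutions with boundary conditions (6.3), $L_n\to\infty$ and $\Psi_n(0)\le\eta$. Along a subsequence, they converge to a solution on $\mathbb R$ that has fluxes $\mathbf J_-$ and tends to $M_-$ at $-\infty$. If $\Psi_n(0)=\eta$ for all $n$, this solution is a shock profile as in Theorem 2.*

*Proof.* The constant states that satisfy the bounds of Propositions 4 and 5 form a compact set. By Lemma 10(a), the only one with $\mathbf J=\mathbf J_-$ and $\Psi=0$ is $M_-$. So for small $\eta$, any of them that satisfies (6.5) and $0\le\Psi\le\eta$ is close to $M_-$. By Lemma 10(b), it equals $M_-$. Fix such an $\eta$.

Lemma 2 gives a limit solution on $\mathbb R$. It satisfies (6.5), and $0\le\Psi\le\eta$ on $(-\infty,0]$. So its only end state at $-\infty$ is $M_-$, and its fluxes are $\mathbf J_-$.

If $\Psi(0)=\eta$, every end state at $+\infty$ has fluxes $\mathbf J_-$ and satisfies $u(s-s_-)\ge\eta$. By Lemma 10(a), it is the unique other state $M_+$, and it has the stated properties. ∎

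### 6.4. Proof of Theorem 2

Fix $\Lambda$ with $\Lambda\int_{v_1<0}v_1^2M_-\,dv>p_-+1$. In (6.3), take

$$\kappa=\tau,\qquad\phi_w=0,\qquad F_w=(1+\Lambda\tau)M_-,\qquad0\le\tau\le1.$$

This fixes $B$, and then $\eta$ by Lemma 12.

At $\tau=1$ we have $\phi'(L)=0$, so $p\ge N_2(L)>p_-+1$. Hence there is no solution with $\tau=1$ and $\Psi(0)\le\eta$.

Suppose that, for some $L$, no solution on the path has $\Psi(0)=\eta$. Then the fixed points with $\Psi(0)\le\eta$ form a compact set that is open in $\Sigma$. Its slice at $\tau=0$ has index $1$ by Lemma 11, while its slice at $\tau=1$ is empty. This contradicts homotopy invariance.

So for every $L\ge1$ there is a solution with $\Psi(0)=\eta$. Lemma 12 completes the proof. ∎

### 6.5. Proof of Theorem 3

Take $\kappa=0$. Join the wall data $(M_-,0)$ to $(F_w,\phi_w)$ in two stages. First follow $(M_{\tau\phi_w},\tau\phi_w)$ for $0\le\tau\le1$. Then interpolate linearly from $M_{\phi_w}$ to $F_w$. By convexity of $G$ and $H$, and by (6.4), every solution on this path satisfies

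$$\Psi\le\mathcal B(F_w,\phi_w)<u(s_+-s_-)\quad\text{on }[-L,L].\tag{6.7}$$

Let $\eta$ be given by Lemma 12. For large $L$, no solution on the path has $\Psi(0)=\eta$. Otherwise Lemma 12 would give a shock profile satisfying (6.7), whereas a shock profile has $\Psi(+\infty)=u(s_+-s_-)$.

By Lemma 11 and homotopy invariance, for all large $L$ there is a solution with wall data $(F_w,\phi_w)$ and $\Psi(0)<\eta$. By Lemma 12, its fluxes tend to $\mathbf J_-$ as $L\to\infty$. Translate the right wall to the origin and apply Lemma 2. We obtain a solution on $(-\infty,0]$ with the required wall data and with fluxes $\mathbf J_-$. Each of its end states is $M_-$ or $M_+$, and (6.7) excludes $M_+$.

Finally, let $F_w=0$ and $u\to\infty$, with $\phi_w$ and $T$ fixed. Then $\mathcal B/u$ stays bounded. The downstream state satisfies

$$\rho_+\le p_-,\qquad u_+^2<1+\tfrac53T_+,\qquad\tfrac12u_+^2+\tfrac52T_++\log\rho_+=b_-.$$

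These relations give $T_+\ge cu^2$, and then $\rho_+\le p_-/T_+\le C$. Hence $s_+-s_-\to\infty$, and (1.5) holds for large $u$. ∎
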